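\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\MS}{\mathrm{SS}}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\osc}{osc}

\title{The Hofer completion does not embed\\ in the Humili\`ere completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $n\ge 3$ and any coefficient field, the natural map from the Hofer completion of the group of compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$ to its spectral completion is not injective. The same holds for Lagrangians in cotangent bundles. As an application, we determine in which sets of characteristics an element of the Hofer completion can be spectrally trivial.
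\end{abstract}

\section{Introduction}

Let $\Ham_c(\R^{2n})$ be the group of compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$. It has two classical conjugation-invariant norms: Hofer's norm $\|\cdot\|$ \cite{Hof} and Viterbo's spectral norm $\gamma_\kk$ \cite{V92}. The latter is defined using homology with coefficients in a field $\kk$, and depends only on the characteristic of $\kk$. The two norms agree in a $C^1$-neighborhood of the identity \cite{BP}, and $\gamma_\kk\le\|\cdot\|$ everywhere. Hence the identity extends to a continuous homomorphism
\[
  \pi_\kk\colon \overline{\Ham}(\R^{2n})\longrightarrow \widehat{\Ham}_\kk(\R^{2n})
\]
from the completion for $\|\cdot\|$ to the completion for $\gamma_\kk$.

The first group consists of the time-one maps of Hamiltonians of finite energy, with no regularity assumed. The second was introduced by Humili\`ere \cite{Hum}, one of whose aims was to compare spectral convergence with Hofer convergence. Its elements, and their Lagrangian analogues, have supports \cite{V22} and sheaf quantizations \cite{AI,GV,AGHIV}, and its loops are studied in \cite{HJL}. These tools see an element of the Hofer completion through its image under $\pi_\kk$. This raises the question whether $\pi_\kk$ is injective, that is, whether the non-degeneracy of the spectral norm survives completion in Hofer's metric.

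The two norms are known to differ on a large scale in other settings \cite{SV}. It is also known that min-max values can depend on the coefficients, both for generating functions \cite{Wei} and in Floer theory \cite{KSh}. Such results do not decide the question, because an element of $\ker\pi_\kk$ must come from a sequence that is \emph{Cauchy} for Hofer's norm. To our knowledge the question has remained open. We answer it in the negative, for every field, in all dimensions $2n\ge6$.

\begin{theorem}\label{th:main}
Let $n\ge3$ and let $p$ be a prime. There is a family $(\Psi_s)_{0<s\le1}$ in $\Ham_c(\R^{2n})$, supported in a fixed compact set, such that
\begin{enumerate}
\item[(i)] $\|\Psi_s^{-1}\Psi_{s'}\|\le 8|s-s'|$ for all $s,s'$;
\item[(ii)] $\gamma_\kk(\Psi_s)\le16s$ if $\chr\kk\ne p$;
\item[(iii)] $\liminf_{s\to0}\gamma_\kk(\Psi_s)>0$ if $\chr\kk=p$.
\end{enumerate}
If $N$ is a closed connected oriented manifold containing $\R^n$ as an open subset, then (ii) and (iii) also hold for the spectral norm of the Lagrangian $\Psi_s(0_N)\subset T^*N$.
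\end{theorem}

By (i), $\Psi_s$ has a limit in $\overline{\Ham}(\R^{2n})$. The limit is non-trivial by (iii), and by (ii) it lies in $\ker\pi_\kk$ whenever $\chr\kk\neq p$. So \emph{$\pi_\kk$ is not injective for any field $\kk$}. In the same way, when $\dim N\ge3$, the Hofer completion of the Hamiltonian orbit of the zero section does not inject into its spectral completion.

The limit is a commutator $[g,hgh^{-1}]$, where $g$ is supported in a small open set $Q$ and $h$ is built from the flow of the non-smooth Hamiltonian $|\xi|$. The part of the micro-support of $h$ that leads from $Q$ back to $Q$ has $p$-torsion coefficients. In other characteristics $h$ therefore displaces $Q$, and the commutator is trivial.

Theorem~\ref{th:main} is proved in Section~\ref{sec:proof}. In Section~\ref{sec:app}, we describe all relations between the kernels of the maps $\pi_\kk$, and obtain a continuum of closed normal subgroups of the Hofer completion.

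\section{Preliminaries}

We identify $\R^{2n}$ with $T^*\R^n$, with coordinates $(x;\xi)$, and write $B_r\subset\R^n$ for the open ball of radius $r$ centered at $0$. Hofer's norm $\|\phi\|$ is the infimum of $\int_0^1\osc H_r\,dr$ over the compactly supported Hamiltonians $H$ generating $\phi$.

\subsection{Spectral norms}\label{subsec:spec}

We refer to \cite{V92,Th} for this subsection. Let $N$ be a closed connected oriented manifold and $U\subset N$ an open subset diffeomorphic to a Euclidean space. Let $L=\phi(0_N)$, where $\phi$ is generated by a Hamiltonian with compact support in $T^*U$. Then $L$ has a generating function quadratic at infinity $S\colon E\to\R$, normalized to have critical value $0$ over $N\setminus U$. For a ring $R$ and $a\in\R$, set
\[
  M_a(L;R)=H_*(E,\{S<a\};R).
\]
There are natural maps $M_a\to M_{a'}$ for $a\le a'$. Up to a shift of degree, this system does not depend on $S$, and $M_a(L;R)\simeq H_*(N;R)$ for $a\ll0$. One defines
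\[
  c_+(L;\kk)=\sup\{a\mid [N]\text{ has non-zero image in }M_a(L;\kk)\}\ge0 .
\]
By duality, the spectral norm of $L$ is $\gamma_\kk(L)=c_+(\phi(0_N);\kk)+c_+(\phi^{-1}(0_N);\kk)$.

The graph of $\phi\in\Ham_c(\R^{2n})$ is the Lagrangian
\[
  \Gamma_\phi=\{(X,\xi;\,\Xi-\xi,\,x-X)\mid \phi(x;\xi)=(X;\Xi)\}\subset T^*\R^{2n}.
\]
It extends by the zero section to $T^*S^{2n}$. We write $M_a(\phi;R)$ and $c_+(\phi;\kk)$ for its invariants. Then $\gamma_\kk(\phi)=\gamma_\kk(\Gamma_\phi)=c_+(\phi;\kk)+c_+(\phi^{-1};\kk)$.

\subsection{Sheaves and kernels}\label{subsec:sheaves}

Fix a field $\kk$. We use the notation of \cite{KS} for sheaves and their micro-supports $\MS$. For a manifold $X$, write $(x,t;\xi,\tau)$ for the points of $T^*(X\times\R)$, and let $\rho(x,t;\xi,\tau)=(x;\xi/\tau)$ on $\{\tau>0\}$.

Let $\star$ be the convolution in $t$. The Tamarkin category $\cD(X)$ consists of the complexes of sheaves $F$ on $X\times\R$ with $F\star\kk_{[0,\infty)}\xrightarrow{\sim}F$; see \cite{Tam,GS}. For any complex $F$, the micro-supports of $F$ and $F\star\kk_{[0,\infty)}$ agree in $\{\tau>0\}$. We set $O_X=\kk_{X\times[0,\infty)}$ and $O=O_{\R^n}$.

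Let $T_c$ be the translation by $c$ in $t$. For $c\ge0$ there are natural morphisms $\tau_c\colon F\to T_cF$ in $\cD(X)$. The interleaving pseudo-distance $d(F,G)$ is the infimum of $a+b$ over $a,b\ge0$ such that there are morphisms $F\to T_aG$ and $G\to T_bF$ whose two compositions equal $\tau_{a+b}$. It does not increase under restriction to a submanifold of $X$. We use two known facts.

\begin{enumerate}
\item[(A)] If $d(F,G)=0$, then $\MS(F)$ and $\MS(G)$ agree in $\{\tau>0\}$. This is a special case of the lower semicontinuity of the micro-support under limits; see \cite[\S6]{GV} and \cite[\S2.3]{AIKL}.
\item[(B)] Let $L$ and $S$ be as in \S\ref{subsec:spec}. The sheaf quantization $F_L\in\cD(N)$ of $L$ \cite{GKS,Gui} is, up to a shift, the proper direct image of $\kk_{\{t+S\ge0\}}$. Poincar\'e duality identifies $H^*(N;F_L|_{t=-a})$ with $M_a(L;\kk)$, and $\tau_c$ with the map $M_a\to M_{a+c}$. Moreover $d(F_L,O_N)\le\gamma_\kk(L)$ by \cite[Rem.~6.12]{GV}.
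\end{enumerate}

Set $Y=\R^n\times\R$. For a bounded complex $K$ on $Y\times Y$, let
\[
  \Lambda(K)=\{(\alpha,\beta)\in T^*Y\times T^*Y\mid(\alpha,-\beta)\in\MS(K)\}.
\]
We call $K$ \emph{admissible} if both projections are proper on its support and if, for $(\alpha,\beta)\in\Lambda(K)$, we have $\tau(\alpha)=\tau(\beta)$, and $\alpha$ is a zero covector exactly when $\beta$ is. We write the composition of kernels as a product. For admissible kernels, the estimates of \cite[\S1.6]{GKS} give
\begin{equation}\label{eq:comp}
  \Lambda(KK')\subset\Lambda(K)\circ\Lambda(K'),\qquad \MS(KF)\subset\Lambda(K)\circ\MS(F).
\end{equation}
They also hold for families of kernels depending on $r\in\R$, in which case the covectors $\sigma$ dual to $r$ are added.

By \cite[Prop.~5.4.5]{KS}, an admissible kernel depends on $t'$ and $t$ only through $t'-t$. It therefore acts on $\cD(\R^n\times P)$, for any manifold $P$, and commutes with $T_c$ and $\tau_c$. All kernels below are admissible and have admissible inverses, so they act by isometries. They are of three kinds.

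\paragraph{Hamiltonian kernels.}
Let $H_r$ be a compactly supported Hamiltonian on $\R^{2n}$, with flow $\phi_r$. Define $\widetilde H_r=\tau H_r\circ\rho$ on $\{\tau>0\}$ and $\widetilde H_r=0$ elsewhere. This function is smooth and homogeneous off the zero section of $T^*Y$. Its flow $\widetilde\phi_r$ covers $\phi_r$ on $\{\tau>0\}$. By \cite[Thm.~3.7]{GKS} there is a unique family of kernels $\cK$ on $Y\times Y\times\R$ which is $\kk_\Delta$ at $r=0$ and whose micro-support, off the zero section, is
\begin{equation}\label{eq:GKS}
  \{(\alpha,-\beta,r,\sigma)\mid \alpha=\widetilde\phi_r(\beta),\ \sigma=-\widetilde H_r(\alpha)\}.
\end{equation}
We write $K_\phi$ for its restriction to $r=1$, where $\phi=\phi_1$ and the isotopy is understood. Off the zero section, $\MS(K_\phi F)=\widetilde\phi_1(\MS(F))$.

By \cite[Prop.~3.12]{GKS}, a family of sheaves whose micro-support is carried by $\widetilde\phi_r$ is determined by its value at $r=0$. In particular, the image of $O$ depends only on the Hamiltonian near the moving Lagrangian $\phi_r(0_{\R^n})$. We may thus cut off the Hamiltonian elsewhere. In the situation of (B) with $U=\R^n$, we have $F_L|_{U\times\R}\simeq K_\phi O$.

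\paragraph{Shears.}
For $u\in C^\infty(\R^n)$, let $\Sigma_u$ be the constant sheaf on $\{x'=x,\ t'=t-u(x)\}$. It covers the map $\varsigma_u(x;\xi)=(x;\xi+du(x))$, and $\Sigma_uO\simeq\kk_{\{t+u\ge0\}}$.

\paragraph{Thickenings.}
For $s\ge0$ let $E_s=\{(x,t)\mid |x|\le1,\ |t|\le s\sqrt{1-|x|^2}\}$, and let $\Theta_s$ be the constant sheaf on $\{(y',y)\in Y\times Y\mid y'-y\in E_s\}$. For $s>0$ this is the kernel of the geodesic flow of a flat metric on $Y$ \cite[Ex.~3.11]{GKS}. On $\{\tau>0\}$ it covers
\[
  \theta_s(x;\xi)=\Bigl(x-\frac{\xi}{\sqrt{|\xi|^2+s^2}};\ \xi\Bigr).
\]
The same example, applied to $\R^n$, shows that $\Theta_0$ has inverse $\kk_{\{|x'-x|<1,\ t'=t\}}[n]$.

On $\cD(\R^n\times P)$, the kernel $\Theta_s$ acts by convolution with the constant sheaf on the closed set $E_s^+=E_s+(\{0\}\times[0,\infty))$. The inclusions $T_sE_s^+\subset E_0^+\subset E_s^+$ give an interleaving of size $s$. Since the kernels act by isometries, we get
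\begin{equation}\label{eq:theta}
  d(\Theta_sF,\Theta_0F)\le s,\qquad d(\Theta_s^{-1}F,\Theta_0^{-1}F)\le s .
\end{equation}

\subsection{Comparison with the spectral norms}

The following lemma is a local form of the comparison between $d$ and $\gamma_\kk$ in \cite{GV}.

\begin{lemma}\label{lem:compare}
\leavevmode
\begin{enumerate}
\item Let $L$ be as in \S\ref{subsec:spec} and $\delta=d(F_L|_{U\times\R},O_U)$. Then $M_a(L;\kk)\to M_{a'}(L;\kk)$ vanishes whenever $a>0$ and $a'>a+\delta$. Moreover $c_+(L;\kk)\le\delta\le\gamma_\kk(L)$.
\item Let $\phi\in\Ham_c(\R^{2n})$, and let $N$ be as in Theorem~\ref{th:main}. Suppose that $d(K_\phi F,F)\le e$ for all $P$ and all $F\in\cD(\R^n\times P)$. Then both $\gamma_\kk(\phi)$ and $\gamma_\kk(\phi(0_N))$ lie between $d(K_\phi O,O)$ and $2e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $a>0$, the sheaf $F_L|_{t=-a}$ has compact support in $U$. Hence $M_a(L;\kk)\simeq H_c^*(U;F_L|_{t=-a})$. If $a'-a>\delta$, then over $U$ the morphism $\tau_{a'-a}$ factors through $T_cO_U$ for some $c\ge0$. This sheaf vanishes on $\{t=-a\}$, so $M_a\to M_{a'}$ is zero. Letting $a\to0$ gives $c_+(L;\kk)\le\delta$. The last inequality follows from (B).

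(2) The hypothesis also holds for $K_\phi^{-1}$. The assertion on $\phi(0_N)$ then follows from (1), applied to $\phi$ and $\phi^{-1}$.

For the graph, take $P=\R^n$ with coordinate $w$, and let $b(x,w)=\langle x,w\rangle$. Conjugating $\phi\times\mathrm{id}$ by the shear $\varsigma_b$ gives a map that sends the zero section of $T^*\R^{2n}$ to $\Gamma_\phi$. It is generated by a Hamiltonian whose support meets the graphs $\Gamma_{\phi_r}$ in a compact set. Cutting it off, we obtain
\[
  F_{\Gamma_\phi}|_{\R^{2n}\times\R}\simeq\Sigma_{-b}K_\phi\Sigma_b\,O_{\R^{2n}} .
\]
This sheaf is within $e$ of $O_{\R^{2n}}$, so $c_+(\phi;\kk)\le e$ by (1). Likewise $c_+(\phi^{-1};\kk)\le e$. Its restriction to $\{w=0\}$ is $K_\phi O$, which gives the lower bound.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

Fix $n\ge3$ and a prime $p$. We begin with a function whose critical set has $p$-torsion local homology.

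\begin{lemma}\label{lem:f}
There is a compactly supported smooth function $f$ on $\R^n$ whose critical points in $\overline{B_2}$ form a circle $C\subset B_{1/4}\cap f^{-1}(0)$, and such that each of the two complexes
\[
  V_\pm=R\Gamma\bigl(C;(R\Gamma_{\{\pm f\ge0\}}\kk_{\R^n})|_C\bigr)
\]
vanishes if and only if $\chr\kk\ne p$.
\end{lemma}

\begin{proof}
Take a round circle $C\subset B_{1/4}$, with tubular coordinates $(\vartheta,w,x')\in\R/2\pi\Z\times\mathbb{C}\times\R^{n-3}$. Near $C$, set
\[
  f_1=\mathrm{Re}(e^{-i\vartheta}w^p)+|x'|^2 .
\]
The critical set of this function is $C$. Extend it generically to $\overline{B_3}$, so that it has finitely many other critical points. Since $B_3\setminus C$ is connected, a diffeomorphism with compact support in $B_3\setminus C$ moves these points out of $\overline{B_2}$. We transport $f_1$ by this diffeomorphism and cut it off outside a neighborhood of $\overline{B_2}$. This gives $f$.

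For fixed $\vartheta$, the set $\{\pm\mathrm{Re}(e^{-i\vartheta}w^p)<0\}$ consists of $p$ sectors. They are permuted cyclically as $\vartheta$ goes around the circle. The term $\pm|x'|^2$ only shifts degrees, by $0$ or $n-3$. Hence $(R\Gamma_{\{\pm f\ge0\}}\kk_{\R^n})|_C$ is a shifted local system with stalk $\kk^p/\kk$, whose monodromy $m$ is induced by a cyclic permutation. Its cohomology consists of the kernel and the cokernel of $1-m$. The characteristic polynomial of $m$ is $1+X+\dots+X^{p-1}$, so $\det(1-m)=p$.
\end{proof}

Choose $0<\varepsilon<1/4$ such that $|df|>3\varepsilon$ on $\overline{B_2}\setminus B_{1/4}$, and set
\[
  Q=\{(x;\xi)\mid |x|<\varepsilon,\ |\xi|<\varepsilon\},\qquad
  Z=\begin{cases}\emptyset&\text{if }\chr\kk\ne p,\\ Q\cap\{\xi=0\}&\text{if }\chr\kk=p.\end{cases}
\]
The next lemma is the only step in which the field matters.

\begin{lemma}\label{lem:key}
Let $\varphi$ be a smooth function on $\R^n$ such that $\varphi=\pm f+a$ on $B_{1/2}$ for some constant $a$, and $|d\varphi|>2\varepsilon$ on $\overline{B_2}\setminus B_{1/4}$. For $R\in\{1,3\}$ set
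\[
  A=\{(x,y,z)\in B_\varepsilon\times B_\varepsilon\times\R^n\mid |x-z|<1,\ |y-z|\le R\}.
\]
Let $q(x,y,z)=(x,y,-\varphi(z))$ and $W=Rq_!\kk_A$. Then the set of points $(x,y,t;\xi,\eta,\tau)\in\MS(W)$ with $\tau>0$ and $|\xi|,|\eta|<\varepsilon\tau$ is empty if $\chr\kk\neq p$. If $\chr\kk=p$, it is $\{t=-a,\ \xi=\eta=0,\ \tau>0\}$.
\end{lemma}

\begin{proof}
The sheaf $\kk_A$ is the pull-back of an external product by the submersion $(x,y,z)\mapsto(x-z,y-z)$. So every $(x,y,z;\xi,\eta,\zeta)\in\MS(\kk_A)$ satisfies
\begin{equation}\label{eq:SSA}
  \zeta=-\xi-\eta,\qquad \xi=0\text{ unless }|x-z|=1,\qquad \eta=0\text{ unless }|y-z|=R .
\end{equation}
The map $q$ is proper on the support of $\kk_A$. By \cite[Prop.~5.4.4]{KS}, a point of $\MS(W)$ as in the statement comes from a point of $\MS(\kk_A)$ with $t=-\varphi(z)$ and $\zeta=-\tau\,d\varphi(z)$. Then $|z|<2$ and $|d\varphi(z)|<2\varepsilon$, so $z\in B_{1/4}$. Now \eqref{eq:SSA} forces $\xi=\eta=0$. Hence $d\varphi(z)=0$, so $z\in C$ and $t=-a$.

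It remains to decide whether the points $\omega=(x,y,-a;0,0,1)$ belong to $\MS(W)$. By Sard's theorem we can choose $r_0\in(1/4,1/2)$ such that $\partial B_{r_0}$ is transverse to $f^{-1}(0)$. Decompose $A$ into the closed subset $A'=B_\varepsilon\times B_\varepsilon\times\overline{B_{r_0}}$ and its complement $A''$.

We claim that $\omega\notin\MS(Rq_!\kk_{A''})$. Otherwise, there is a point $z$ with $r_0\le|z|<2$ and $\varphi(z)=a$ such that $(x,y,z;0,0,-d\varphi(z))\in\MS(\kk_{A''})$. If $|z|>r_0$, this contradicts \eqref{eq:SSA}, since $d\varphi(z)\neq0$. If $|z|=r_0$, then $f(z)=0$ and $df(z)$ is conormal to $\partial B_{r_0}$, contrary to the choice of $r_0$.

So $\omega\in\MS(W)$ if and only if $\omega\in\MS(Rq_!\kk_{A'})$. The latter sheaf is the pull-back of the sheaf $W_0=R(-\varphi)_*\kk_{\overline{B_{r_0}}}$ on $\R$, which is locally constant on a punctured neighborhood of $-a$. Thus $\omega\in\MS(W)$ if and only if the complex
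\[
  (R\Gamma_{[-a,\infty)}W_0)_{-a}\simeq
  R\Gamma\bigl(\varphi^{-1}(a);(R\Gamma_{\{\varphi\le a\}}\kk_{\overline{B_{r_0}}})|_{\varphi^{-1}(a)}\bigr)
\]
is non-zero. At the points of $\varphi^{-1}(a)\setminus C$, we have $-d\varphi\notin\MS(\kk_{\overline{B_{r_0}}})$, so the sheaf on the right has zero stalk there. The complex is therefore $V_\mp$, and Lemma~\ref{lem:f} concludes.
\end{proof}

We now define the diffeomorphisms. For $s>0$ let $h_s=\theta_s^{-1}\varsigma_f\theta_s$, and for $s\ge0$ let $J_s=\Theta_s^{-1}\Sigma_f\Theta_s$. Over $B_\varepsilon\times B_\varepsilon$, the kernel $J_0^{\pm1}=\Theta_0^{-1}\Sigma_{\pm f}\Theta_0$ is the pull-back of $W[n]$ by $(x,t',y,t)\mapsto(x,y,t'-t)$, where $\varphi=\pm f$ and $R=1$. Lemma~\ref{lem:key} thus gives
\begin{equation}\label{eq:displace}
  (\alpha,\beta)\in\Lambda(J_0^{\pm1})\ \text{ and }\ \alpha,\beta\in\rho^{-1}(Q)
  \quad\Longrightarrow\quad \alpha,\beta\in\rho^{-1}(Z).
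\end{equation}

Let $\kappa\colon[0,\infty)\to[0,\infty)$ be smooth and non-increasing, equal to a constant $a>0$ near $0$, zero on $[\varepsilon/2,\infty)$, and with $|\kappa'|<\varepsilon$. Set $u(x)=\kappa(|x|)$. Cutting off the Hamiltonian of the shears $\varsigma_{ru}$ and reparametrizing time, we get a Hamiltonian $G_r$ with compact support in $Q$ which vanishes for $r\notin[0,1]$. Its time-one map $g$ agrees with $\varsigma_u$ near the zero section, and $K_gO\simeq\Sigma_uO$. Let $\cK$ be its family of kernels. We set
\[
  g_s=h_sgh_s^{-1},\qquad \psi_s=g^{-1}g_s^{-1}g\,g_s\qquad(s>0),
\]
\[
  K'_s=J_sK_gJ_s^{-1},\qquad P_s=K_g^{-1}{K'_s}^{-1}K_gK'_s\qquad(s\ge0).
\]
For $s>0$, the diffeomorphism $g_s$ is generated by $G_r\circ h_s^{-1}$. This Hamiltonian is supported in $h_s(Q)$, which lies in a compact set independent of $s$. The family $J_s\cK J_s^{-1}$ is $\kk_\Delta$ at $r=0$, and its micro-support is bounded by the set \eqref{eq:GKS} for this Hamiltonian. By uniqueness $K'_s\simeq K_{g_s}$, and hence $P_s\simeq K_{\psi_s}$. The word $P_s$ contains eight factors $\Theta_s^{\pm1}$, so \eqref{eq:theta} gives
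\begin{equation}\label{eq:P}
  d(P_sF,P_0F)\le8s\qquad\text{for all }P\text{ and all }F\in\cD(\R^n\times P).
\end{equation}

\begin{lemma}\label{lem:diag}
Let $(\alpha,\beta)\in\Lambda(K'_0)$. If $\alpha$ or $\beta$ lies in $\rho^{-1}(Q\setminus Z)$, then $\alpha=\beta$.
\end{lemma}

\begin{proof}
Consider the family $\cK'=J_0\cK J_0^{-1}$. It is constant and equal to $\kk_\Delta$ for $r<0$, and it is constant and equal to $K'_0$ for $r>1$. Let $\Omega$ be the open set of points $(\alpha,-\beta,r,\sigma)$ such that $\alpha$ or $\beta$ lies in $\rho^{-1}(Q\setminus Z)$.

By \eqref{eq:comp} and \eqref{eq:GKS}, a point of $\MS(\cK')$ with $\sigma\ne0$ comes from pairs
\[
  (\alpha,\alpha_1)\in\Lambda(J_0),\qquad(\beta_1,\beta)\in\Lambda(J_0^{-1}),
\]
where $\alpha_1$ is the image of $\beta_1$ under the flow of $\widetilde G$ at time $r$, and $\widetilde G_r(\alpha_1)\ne0$. Then $\alpha_1\in\rho^{-1}(Q)$. The flow of $G$ preserves $Q$, so also $\beta_1\in\rho^{-1}(Q)$. By \eqref{eq:displace}, the point does not lie in $\Omega$.

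Hence $\MS(\cK')\cap\Omega\subset\{\sigma=0\}$. By the involutivity theorem \cite[Thm.~6.5.4 and Prop.~6.5.2]{KS}, this set is a union of integral curves of the Hamiltonian vector field of $\sigma$. These curves are the lines along which only $r$ varies. Following such a line from $r>1$ to $r<0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We will take $\Psi_s=\chi^{-1}\psi_s\chi$ for a fixed $\chi\in\Ham_c(\R^{2n})$, chosen in the last step.

\smallskip\noindent\emph{Proof of (i).}
The maps $\theta_s$ are the time-one maps of the commuting Hamiltonians $\sqrt{|\xi|^2+s^2}$, up to a global sign. The path $s\mapsto\theta_s$ is therefore generated, up to this sign, by $s/\sqrt{|\xi|^2+s^2}$, which takes values in $[0,1]$. The path $s\mapsto h_s$ is generated by a difference $k_s$ of two functions with values in $[0,1]$, so $|k_s|\le1$. The path $s\mapsto g_s$ is generated by $k_s-k_s\circ g_s^{-1}$, which has compact support and oscillation at most $4$. Hence $\|g_s^{-1}g_{s'}\|\le4|s-s'|$, and (i) follows from the bi-invariance of Hofer's metric.

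\smallskip\noindent\emph{Proof of (ii).}
Suppose that $\chr\kk\ne p$, so that $Z=\emptyset$. We apply to kernels the argument of \cite[Lem.~3.1]{AGHIV}. Consider the family $\cK^{-1}K'_0\,\cK$, where inverses and compositions are taken for each $r$. By \eqref{eq:comp} and \eqref{eq:GKS}, on its micro-support we have
\[
  \sigma=\widetilde G_r(\alpha)-\widetilde G_r(\beta)\qquad\text{for some }(\alpha,\beta)\in\Lambda(K'_0).
\]
If one of the two terms is non-zero, then $\alpha=\beta$ by Lemma~\ref{lem:diag}. So $\sigma=0$ in all cases, and the family is constant in $r$ by \cite[Prop.~5.4.5]{KS}. This shows that $K_g^{-1}K'_0K_g\simeq K'_0$, that is, $P_0\simeq\kk_\Delta$.

By \eqref{eq:P}, we get $d(K_{\psi_s}F,F)\le8s$ for all $F$. This bound is invariant under conjugation by $K_\chi$. Lemma~\ref{lem:compare}(2) now gives (ii), for both $\Psi_s$ and $\Psi_s(0_N)$.

\smallskip\noindent\emph{Proof of (iii).}
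We may assume that $\kk=\F_p$. Let $F=J_0O$. We first show that $d(P_0F,F)>0$.

We have $\Theta_0O\simeq O$. The superlevel sets of $u$ are convex, so their intersections with closed balls are empty or contractible. Hence $\Theta_0\Sigma_uO\simeq\Sigma_vO$, where
\[
  v(z)=\max_{|y-z|\le1}u(y)=\kappa\bigl(\max(|z|-1,0)\bigr).
\]
The function $v$ is smooth, equals $a$ on $B_1$, and satisfies $|dv|<\varepsilon$. We obtain
\[
  F\simeq\Theta_0^{-1}\Sigma_fO,\qquad K'_0F\simeq J_0K_gO\simeq\Theta_0^{-1}\Sigma_{f+v}O .
\]
Both $\varphi=f$ and $\varphi=f+v$ satisfy the hypotheses of Lemma~\ref{lem:key}. For $R=3$ the condition on $y$ in that lemma is vacuous, and $W\star\kk_{[0,\infty)}[n]$ is the pull-back of $\Theta_0^{-1}\Sigma_\varphi O$ by $(x,y,t)\mapsto(x,t)$. Therefore, inside $\rho^{-1}(Q)$,
\begin{equation}\label{eq:levels}
  \MS(F)=\{\xi=0,\ t=0\},\qquad\MS(K'_0F)=\{\xi=0,\ t=-a\}.
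\end{equation}

Choose $x_0$ with $du(x_0)\ne0$. Let $\beta_0=(x_0,-a;0,1)$, and let $\alpha$ be its image under the lift of $g$. Then $\rho(\alpha)=(x_0;du(x_0))\in Q\setminus Z$, and $\alpha\in\MS(K_gK'_0F)$ by \eqref{eq:levels}.

Suppose that $\alpha$ also belongs to $\MS(K'_0K_gF)$. By \eqref{eq:comp} and Lemma~\ref{lem:diag}, we get $\alpha\in\MS(K_gF)$. Then $\beta_0\in\MS(F)$, which contradicts \eqref{eq:levels} since $a\neq0$. So the two micro-supports differ, and (A) gives
\[
  \delta:=d(P_0F,F)=d(K_gK'_0F,K'_0K_gF)>0 .
\]

Now fix $s_0>0$ with $s_0\le\delta/8$. By \eqref{eq:theta}, we have $d(J_{s_0}O,F)\le2s_0$. The family $\Theta_{s_0}^{-1}\Sigma_{rf}\Theta_{s_0}O$, for $0\le r\le1$, starts at $O$ and follows the Lagrangians $\theta_{s_0}^{-1}(\mathrm{graph}(r\,df))$. They are moved by the Hamiltonian $\pm f\circ\theta_{s_0}$, whose support meets them in a compact set. Cutting it off, we find $\chi\in\Ham_c(\R^{2n})$ with $K_\chi O\simeq J_{s_0}O$. For $\Psi_s=\chi^{-1}\psi_s\chi$, inequality \eqref{eq:P} gives
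\[
  d(K_{\Psi_s}O,O)=d(P_sJ_{s_0}O,J_{s_0}O)\ge\delta-4s_0-8s\ge\delta/2-8s .
\]
By Lemma~\ref{lem:compare}(2), this is a lower bound for both $\gamma_\kk(\Psi_s)$ and $\gamma_\kk(\Psi_s(0_N))$.
\end{proof}

\begin{remarks}\leavevmode
\begin{enumerate}
\item As $s\to0$, the set $\theta_s(Q)$ tends to a ring near $\{|x|=1\}$, spanned by a disk in the zero section. The shear $\varsigma_f$ displaces this set from itself, except along the circle $C$. The limit costs finite Hofer energy because $\sqrt{|\xi|^2+s^2}$ converges uniformly.
\item The assumption $n\ge3$ is used only in Lemma~\ref{lem:f}. We do not know whether $\pi_\kk$ is injective for $n=1$ or $n=2$. Nor do we know whether a non-trivial element can lie in $\ker\pi_\kk$ for all fields at once.
\end{enumerate}
\end{remarks}

\section{An application to normal subgroups}\label{sec:app}

Let $n\ge3$. For $\ell$ zero or prime, write $\gamma_\ell$ and $\pi_\ell$ for the norm and the homomorphism associated with a field of characteristic $\ell$. The function $\gamma_\ell$ extends continuously to $\overline{\Ham}(\R^{2n})$, and it vanishes exactly on $\ker\pi_\ell$. The elements given by Theorem~\ref{th:main} all lie in $\ker\pi_0$. We show that this is forced, and that it is the only constraint.

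\begin{theorem}\label{th:sets}
Let $\mathcal S$ be a set of characteristics. There exists $\Psi\in\overline{\Ham}(\R^{2n})$ with $\{\ell\mid\gamma_\ell(\Psi)=0\}=\mathcal S$ if and only if $\mathcal S$ is empty or contains $0$.
\end{theorem}

\begin{proof}
Any smooth $\Psi\ne\mathrm{id}$ gives $\mathcal S=\emptyset$. Suppose that $0\in\mathcal S$. For each prime $p\notin\mathcal S$, let $\Psi^{(p)}$ be the limit given by Theorem~\ref{th:main}. Conjugation by a homothety multiplies all the norms by the same constant, so we may assume $\|\Psi^{(p)}\|\le2^{-p}$. The product $\Psi=\prod_{p\notin\mathcal S}\Psi^{(p)}$, taken in increasing order, converges in the Hofer completion. Since $\pi_\ell$ is a continuous homomorphism, $\pi_\ell(\Psi)$ is trivial for $\ell\in\mathcal S$. For $\ell\notin\mathcal S$ it equals $\pi_\ell(\Psi^{(\ell)})$, which is non-trivial.

For the converse, we must show that $\gamma_p(\Psi)=0$ implies $\gamma_0(\Psi)=0$. Let $\phi_j\in\Ham_c(\R^{2n})$ converge to $\Psi$ in Hofer's metric, so that $\gamma_p(\phi_j)\to0$. Fix $\eta>0$, and let $\phi$ be a term of the sequence with $\|\phi^{-1}\phi_j\|<\eta$ for all later $j$.

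We first recall why the systems $M_a(\phi;\Z)$ and $M_a(\phi_j;\Z)$ are $\eta$-interleaved. Join $\phi$ to $\phi_j$ by a Hamiltonian $H_r$ of Hofer length less than $\eta$, and choose a smooth family $S_r$ of normalized generating functions for the graphs \cite{Th}. At the critical points of $S_r$ we have $|\partial_rS_r|\le\osc H_r$. Away from them, $\partial_rS_r$ can be cancelled by a compactly supported vector field. Integrating this vector field gives a diffeomorphism $\lambda$ with $|S_1\circ\lambda-S_0|<\eta$. The inclusions of sublevel sets then provide the interleaving.

Choose a regular value $b\in[4\eta,5\eta]$ of the generating function of $\Gamma_\phi$. The group $M_b(\phi;\Z)$ is finitely generated. The natural map from $M_\eta(\phi;\Z)$ to it factors as
\[
  M_\eta(\phi;\Z)\longrightarrow M_{2\eta}(\phi_j;\Z)\longrightarrow M_{3\eta}(\phi_j;\Z)\longrightarrow M_b(\phi;\Z).
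\]
Given $m\ge1$, take $j$ with $\gamma_p(\phi_j)<\eta/m$. The middle arrow is a composition of $m$ maps $M_c\to M_{c+\eta/m}$ with $c>0$. Over $\F_p$, each of them vanishes by Lemma~\ref{lem:compare}(1). Over $\Z$, each of them therefore takes values in $p\,M_{c+\eta/m}(\phi_j;\Z)$, by the exact sequence of the coefficients $\Z\xrightarrow{p}\Z\to\F_p$.

It follows that every element in the image of $M_\eta(\phi;\Z)\to M_b(\phi;\Z)$ is divisible by $p^m$ for all $m$. In a finitely generated group, such an element is torsion. So this map vanishes over $\Q$, and $c_+(\phi;\Q)\le5\eta$. The same argument applies to $\phi^{-1}$. Hence $\gamma_0(\Psi)\le\gamma_0(\phi)+\eta\le11\eta$, and $\eta$ is arbitrary.
\end{proof}

\begin{corollary}
Let $n\ge3$.
\begin{enumerate}
\item The group $\overline{\Ham}(\R^{2n})$ has a continuum of distinct closed normal subgroups that meet $\Ham_c(\R^{2n})$ trivially. In particular, it is not topologically simple.
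\item For any field $\kk$ and any $\eta>0$, some $\phi\in\Ham_c(\R^{2n})$ with $\|\phi\|=1$ is a $\gamma_\kk$-limit of diffeomorphisms of Hofer norm at most $\eta$. Thus Hofer's norm is not lower semicontinuous for $\gamma_\kk$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) For a non-empty set $\Pi$ of primes, the subgroup $\bigcap_{\ell\in\Pi}\ker\pi_\ell$ is closed and normal. It meets $\Ham_c(\R^{2n})$ trivially because each $\gamma_\ell$ is a norm there. It contains $\Psi^{(p)}$ exactly when $p\notin\Pi$, so these subgroups are distinct.

(2) Apply Theorem~\ref{th:main} with $p\neq\chr\kk$. As $s'\to0$, the diffeomorphisms $\Psi_s\Psi_{s'}^{-1}$ converge to $\Psi_s$ for $\gamma_\kk$, and their Hofer norms are at most $8s$. On the other hand, $\|\Psi_s\|\ge\gamma_p(\Psi_s)$ stays bounded away from $0$ as $s\to0$. It suffices to take $s$ small and rescale.
\end{proof}

\end{document}
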